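\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title[Entire solutions with pushed fronts]{Classification of entire solutions of reaction-diffusion equations with pushed fronts}
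\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the entire solutions of monostable reaction-diffusion equations with pushed fronts, in every dimension. Each solution is determined by two measures: one on a ball, for its exponential tail, and one on a sphere, for the fronts that arrive from infinity. We identify exactly which pairs occur. The condition is nonlinear and exhibits a critical dimension. Uniqueness rests on a space-time form of the stable-compact method of Berestycki and Graham.
\end{abstract}

\maketitle

\section{Overview and main results}

This paper classifies the solutions of
\begin{equation}\label{eq:main}
\partial_t u=\Delta u+f(u),\qquad 0\le u\le 1\qquad\text{in }\R\times\R^d
\end{equation}
when $f$ is monostable and its slowest front is pushed. Every large-time local limit of the Cauchy problem is such an \emph{entire} solution, and so is every traveling wave, planar or curved.

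Throughout, $f\in C^2([0,1])$ vanishes at $0$ and $1$, is positive in between, and satisfies $f'(1)<0<f'(0)$. We rescale so that $f'(0)=1$. Planar fronts then exist for all speeds above a minimal value $c\ge2$. We assume that the reaction is \emph{pushed}:
\begin{equation}\label{eq:pushed}
c>2.
\end{equation}
The standard example is $f(u)=u(1-u)(1+bu)$ with $b>2$, for which $c=\sqrt{b/2}+\sqrt{2/b}$ \cite{HadR}. Let $\alpha<1<\beta$ be the roots of $\lambda^2-c\lambda+1$, and set
\[
\gamma:=1-\frac{2\alpha}{c}=\frac{\sqrt{c^2-4}}{c}\in(0,1).
\]
Let $\cE$ be the set of solutions of \eqref{eq:main} other than the constant $1$. We write $\Sp$ for the unit sphere of $\R^d$. All measures are nonnegative.

Our description of $\cE$ begins with a monotonicity property.

\begin{proposition}\label{prop:cone}
Every nonzero $u\in\cE$ satisfies $\partial_tu>0$ and $\partial_t u\ge c|\nabla u|$. The equation $u(T_u(x),x)=\frac12$ defines a $\frac1c$-Lipschitz \emph{arrival time} $T_u\colon\R^d\to\R$.
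\end{proposition}

We put $T_0\equiv+\infty$. To $u\in\cE$ we attach its \emph{tail} and its \emph{front measure},
\begin{equation}\label{eq:data}
h_u(t,\cdot):=\lim_{s\to\infty}e^{s(\Delta+1)}u(t-s,\cdot),\qquad
\nu_u:=\lim_{r\to\infty}r^{\frac{d-1}2}e^{-\frac c2(r+cT_u(r\theta))}\,d\theta .
\end{equation}
The second limit is a weak limit of measures on $\Sp$. We will see that both limits exist, and that
\begin{equation}\label{eq:h}
h_u(t,x)=\int e^{\lambda\cdot x+(1+|\lambda|^2)t}\,d\mu_u(\lambda)
\end{equation}
for a unique finite measure $\mu_u$ on the closed ball $\bar B_\alpha$. Not every such measure arises.

\begin{definition}
A finite measure $\mu$ on $\bar B_\alpha$ is \emph{admissible} if
\[
\cK(\mu):=\sup_\pi\int_{\bar B_\alpha}\int_0^\infty\pi\big(\{\theta\in\Sp:\rho(\alpha-\lambda\cdot\theta)\le1\}\big)^\gamma\,d\rho\,d\mu(\lambda)<\infty,
\]
where $\pi$ ranges over the probability measures on $\Sp$.
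\end{definition}

The main result is the following. It makes no assumption on the symmetry, speed, or width of the solutions.

\begin{theorem}\label{thm:main}
In every dimension $d\ge1$, the map $u\mapsto(\mu_u,\nu_u)$ is a bijection from $\cE$ onto the set of pairs $(\mu,\nu)$ in which $\mu$ is an admissible measure on $\bar B_\alpha$ and $\nu$ is a finite measure on $\Sp$. Moreover:
\begin{enumerate}
\item[(i)] $u\le v$ if and only if $h_u\le h_v$ and $\nu_u\le\nu_v$;
\item[(ii)] the translate $u(\cdot+t_0,\cdot+x_0)$ corresponds to $\big(e^{\lambda\cdot x_0+(1+|\lambda|^2)t_0}\mu_u,\ e^{\frac c2(\theta\cdot x_0+ct_0)}\nu_u\big)$.
\end{enumerate}
\end{theorem}

A planar front of speed $c$ corresponds to an atom of $\nu$, and a faster one to an atom of $\mu$. On the line, admissibility takes a simple form.

\begin{corollary}\label{cor:line}
If $d=1$, then $\cE$ is parametrized by two numbers $\nu(\{\pm1\})\ge0$ and a measure $\mu$ on $(-\alpha,\alpha)$ with $\int(\alpha-|\lambda|)^{-1}d\mu<\infty$.
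\end{corollary}

In particular, a pushed front on the line cannot carry the slowly decaying mode $|\lambda|=\alpha$. In high dimensions, curvature removes this obstruction.

\begin{corollary}\label{cor:dim}
There exists $u\in\cE$ with $\mu_u(\partial B_\alpha)>0$ if and only if
\[
d>1+\frac{2c}{\sqrt{c^2-4}}.
\]
\end{corollary}

We also obtain all traveling waves.

\begin{corollary}\label{cor:waves}
A solution $u\in\cE$ has the form $U(x-\mathbf vt)$ if and only if $\mu_u$ is carried by $\{1+|\lambda|^2+\lambda\cdot\mathbf v=0\}$ and $\nu_u$ is carried by $\{c+\theta\cdot\mathbf v=0\}$.
\end{corollary}

Our comparison arguments follow the \emph{stable-compact method}, which Berestycki and Graham \cite{BG} developed for steady states in unbounded domains. One splits the domain into a part that obeys a maximum principle and a part on which solutions are compact, and runs a deformation on the latter. Here the domain is space-time and the deformation is a shift in time. The region $u\approx1$ is stable, as in \cite{BG}. The region $u\approx0$ is not, but \eqref{eq:pushed} gives it a maximum principle once the tails are ordered. The compact part is the transition layer.

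The deformation can only be completed if the order of the front measures survives when solutions converge. To prove this, we show that in the distant past the front obeys a sublinear heat equation on $\Sp$, forced by the tail. Admissibility is the condition for that equation to have a solution.

\subsubsection*{KPP reactions}
Hamel and Nadirashvili \cite{HN1,HN2} initiated the classification of monostable entire solutions. For concave $f$, they built solutions from measures on the set of planar fronts, proved a partial uniqueness theorem, and conjectured that every solution is a limit of theirs. Zlato\v s \cite{Z} extended the construction beyond concavity, and \cite{HR,AHLTZ} study which of these solutions are transition fronts. The conjecture is the subject of the recent preprint of Guo, Wang, and Zhou \cite{GWZ}. These are the closest predecessors of Theorem~\ref{thm:main}. All of them concern KPP reactions, for which $c=2$.

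\subsubsection*{Pushed and bistable fronts}
Pushed fronts go back to \cite{HadR,Stokes}, and Rothe \cite{Rothe} proved convergence to them. Entire solutions made of two colliding fronts appear in \cite{CG,GM}. We know of no earlier classification under \eqref{eq:pushed}, even for $d=1$.

The minimal front behaves in many ways like a bistable one, and we borrow from that theory. Curved bistable fronts were built in \cite{NT,HMR}, and Lipschitz arrival times were used in \cite{Wang}. The approximation of a nearly flat front by a viscous Hamilton--Jacobi equation or a curvature flow appears in \cite{RR,MN}. Measures on a sphere parametrize traveling graphs of forced mean curvature flow in \cite{MRR}. Our barriers descend from those of Fife and McLeod \cite{FM}. Sliding was developed in \cite{BN}, and sliding in time in \cite{BH}.

\subsubsection*{Sublinear equations}
The solvability of sublinear elliptic equations was studied by Brezis and Kamin \cite{BK}, and was tied to weighted norm inequalities with exponent below one by Verbitsky and coauthors; see \cite{QV}. The condition $\cK(\mu)<\infty$ is a parabolic criterion of this kind.

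\subsection*{Organization}
Section~\ref{sec:tail} constructs the tail and sets up the stable-compact argument. Section~\ref{sec:sphere} treats the equation on the sphere, and Section~\ref{sec:front} shows that it governs the front. We prove uniqueness in Section~\ref{sec:unique} and existence in Section~\ref{sec:exist}. Section~\ref{sec:open} lists two questions. Appendix~\ref{app} contains two facts about the minimal front.

\subsection*{Conventions and classical results}
The letters $C$ and $\eta$ denote positive constants that may change from line to line. Unless stated otherwise, they depend only on $f$ and $d$. We extend $f$ to a $C^2$ function on $\R$ and write $\cP U:=\partial_tU-\Delta U-f(U)$. When $d=1$, $\Sp$ consists of two points, $d\theta$ is counting measure, and angular derivatives vanish.

By parabolic regularity, $\partial_tu$ and the first three spatial derivatives of solutions of \eqref{eq:main} are uniformly bounded. Hence $\cE\cup\{1\}$ and
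\[
\cE_0:=\{u\in\cE:u(0,0)\le\tfrac12\}
\]
are compact under locally uniform convergence. Two ordered solutions that touch are identical. We use the parabolic Harnack inequality and the Gaussian bounds for the heat kernel of $\Sp$, as well as the following.

\begin{enumerate}
\item[(F1)] \emph{Fronts} \cite{HadR,AW}. For each $c'\ge c$ there is a unique decreasing solution $\phi_{c'}$ of $\phi''+c'\phi'+f(\phi)=0$ that connects $1$ to $0$ and equals $\frac12$ at $0$. Its derivative is negative, and $1-\phi_{c'}\asymp|\phi_{c'}'|$ decays exponentially at $-\infty$. At $+\infty$, both $\phi_{c'}$ and $|\phi_{c'}'|$ are positive multiples of $e^{-\lambda z}$ up to exponentially small relative errors. Here $\lambda=\beta$ if $c'=c$. If $c'>c$, then $\lambda<\alpha$ is the smaller root of $\lambda^2-c'\lambda+1$. We write $\phi:=\phi_c$.
\item[(F2)] \emph{Spreading} \cite{AW}. If $c'<c$, a solution with nonzero continuous initial data in $[0,1]$ tends to $1$ uniformly on $\{|x|\le c't\}$. By the gradient bound, for each $\delta>0$ there is then $s_0(\delta,c')$ such that every solution of \eqref{eq:main} with $u(t,x)\ge\delta$ satisfies $u(t+s,x+y)>1-\delta$ for $s\ge s_0$ and $|y|\le c's$.
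\item[(F3)] \emph{Widder's theorem} \cite{Widder,LZ}. A nonnegative solution of $\partial_th=\Delta h+h$ on $\R\times\R^d$ has the form \eqref{eq:h} for a unique finite measure on $\R^d$.
\end{enumerate}

\section{The tail and the stable-compact argument}\label{sec:tail}

\subsection{The tail}
Let $S_s:=e^{s(\Delta+1)}$. The kernel of $S_s$ has exponentially small mass outside $\{|y|\le c_1s\}$ for any $c_1>2$. Since $c>2$, it sees only small values of $u$ in the distant past.

\begin{lemma}\label{lem:past}
There is $\eta_0>0$ with the following property. If $u\in\cE$ and $u(t,x)\le1-\delta$, then for all $s\ge0$ and $m\in(0,1)$,
\begin{gather}
u(t-s,x)\le C_{\delta,m}e^{-ms},\label{eq:growth}\\
S_s[u(t-s)](x)\le C_\delta,\qquad S_s[u(t-s)^2](x)\le C_\delta e^{-\eta_0s}.\label{eq:square}
\end{gather}
\end{lemma}

\begin{proof}
Let $\varphi$ be the principal Dirichlet eigenfunction of a large ball about $x$, with maximum $1$. There is $\eps_0>0$ such that $\eps e^{mt'}\varphi$ is a subsolution while $\eps e^{mt'}\le\eps_0$. By Harnack's inequality, $u(t-s+1)\ge\eps\varphi$ with $\eps=u(t-s,x)/C_m\le\eps_0$. By (F2), the solution with data $\eps_0\varphi$ exceeds $1-\delta$ at $x$ from some time $t_1$ on. Hence $\eps e^{m(s-1-t_1)}\le\eps_0$, which is \eqref{eq:growth}.

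Fix $2<c_1<c'<c$ and let $|y|\le c_1s$. For large $s$, (F2) gives $u(t-c_1s/c',x+y)\le\frac12$. Then \eqref{eq:growth} gives $u(t-s,x+y)\le C_\delta e^{-\eta s}$, with $\eta$ independent of $\delta$. Writing $n(s):=S_s[u(t-s)](x)$, we obtain
\[
S_s[u(t-s)^2](x)\le C_\delta e^{-\eta_0s}\big(n(s)+1\big).
\]
Since $|u-f(u)|\le Cu^2$, Duhamel's formula
\[
n(s)=u(t,x)+\int_0^sS_\sigma[(u-f(u))(t-\sigma)](x)\,d\sigma
\]
and Gr\"onwall's lemma yield \eqref{eq:square}.
\end{proof}

By \eqref{eq:growth}, every $u\in\cE$ has a time translate in $\cE_0$. Every convergent sequence in $\cE$ is brought into $\cE_0$ by a common time shift.

\begin{proposition}\label{prop:tail}
The limit $h_u$ in \eqref{eq:data} exists and has the form \eqref{eq:h}, with $\mu_u$ carried by $\bar B_\alpha$. The map $u\mapsto h_u$ is continuous and commutes with translations. If $u(t,x)\le1-\delta$, then
\begin{equation}\label{eq:L1}
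h_u(t,x)\le C_\delta\qquad\text{and}\qquad S_s[|u-h_u|(t-s)](x)\le C_\delta e^{-\eta_0s}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:square}, the limit exists locally uniformly and
\begin{equation}\label{eq:duhamel}
h_u(t)=u(t)+\int_0^\infty S_\sigma[(u-f(u))(t-\sigma)]\,d\sigma .
\end{equation}
This gives \eqref{eq:L1} and, by dominated convergence, continuity. The limit is a nonnegative solution of the linear equation, so (F3) applies.

Let $c'<c$ and $\theta\in\Sp$. By (F2) and \eqref{eq:L1}, $h_u(-s,c's\theta)\le C$ for large $s$. Hence $\mu_u$ does not charge $\{c'\lambda\cdot\theta>1+|\lambda|^2\}$. Varying $c'$ and $\theta$, we see that it does not charge $\{\alpha<|\lambda|<\beta\}$.

Finally, the product of the kernel of $S_s$ with $e^{\lambda\cdot y-(1+|\lambda|^2)s}$ is a Gaussian probability density centered at $2s\lambda$. If $|\lambda|\ge\beta$, it concentrates on $\{|y|\ge cs\}$, since $2\beta>c$. But $u\le1$ and \eqref{eq:L1} show that $S_s[h_u(-s)\mathbf 1_{|y|\ge cs}](0)\to0$. So $\mu_u(\{|\lambda|\ge\beta\})=0$.
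\end{proof}

In particular $\partial_th_u\ge h_u$.

\subsection{The stable part}
We now show that two solutions with ordered tails need only be compared in the transition layer.

\begin{lemma}\label{lem:stable}
There is $\delta\in(0,\frac12)$ such that the following holds. If $u,v\in\cE$, $h_u\le h_v$, and $u\le v$ on $\{u\ge\delta\}\cap\{v\le1-\delta\}$, then $u\le v$ everywhere.
\end{lemma}

\begin{proof}
Choose $\delta$ so that $f'\le1+\eta_0/2$ on $[0,\delta]$ and $f'\le f'(1)/2$ on $[1-\delta,1]$. The set $\{u>v\}$ is the disjoint union of the open sets $\{v<u<\delta\}$ and $\{1-\delta<v<u\}$. Accordingly $(u-v)_+=w_0+w_1$, where $w_0$ and $w_1$ are bounded, continuous, and nonnegative, with
\[
\partial_tw_0\le\Delta w_0+(1+\tfrac{\eta_0}2)w_0,\qquad\partial_tw_1\le\Delta w_1+\tfrac12f'(1)w_1 .
\]
Because these hold for all past times, $w_1=0$. Also $w_0\le|u-h_u|+|v-h_v|$, so \eqref{eq:L1} gives
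\[
w_0(t,x)\le e^{\eta_0s/2}S_s[w_0(t-s)](x)\to0\qquad\text{as }s\to\infty.\qedhere
\]
\end{proof}

\subsection{The compact part}
Write $v^\sigma:=v(\cdot+\sigma,\cdot)$. We will use the next result twice.

\begin{proposition}\label{prop:slide}
Let $\cF$ be a closed subset of $\cE\times\cE$ that is invariant under simultaneous space-time translations. Suppose that every $(u,v)\in\cF$ satisfies $h_u\le h_v$, and that
\begin{equation}\label{eq:exclude}
(u,v)\in\cF\text{ and }u\ne0\quad\Longrightarrow\quad v\ne0\text{ and }u\ne v^\sigma\text{ for all }\sigma>0.
\end{equation}
Then $u\le v$ for all $(u,v)\in\cF$.
\end{proposition}

\begin{proof}
Fix $(u,v)\in\cF$. For $\sigma\ge0$ we have $h_u\le h_{v^\sigma}$. So if $u\le v^\sigma$ fails, Lemma~\ref{lem:stable} provides a point $(t_\sigma,x_\sigma)$ at which
\begin{equation}\label{eq:point}
u>v^\sigma,\qquad u\ge\delta,\qquad v^\sigma\le1-\delta.
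\end{equation}
Suppose this happens along a sequence $\sigma\to\infty$. Choose $t_\sigma'\le t_\sigma$ with $u(t_\sigma',x_\sigma)=\delta$. By \eqref{eq:growth}, $v(t'_\sigma,x_\sigma)\to0$. Centering at these points and taking a limit, we obtain a pair $(u_\infty,0)\in\cF$ with $u_\infty\neq0$. This contradicts \eqref{eq:exclude}. Therefore
\[
\sigma_*:=\inf\{\sigma\ge0:u\le v^{\sigma'}\text{ for all }\sigma'\ge\sigma\}
\]
is finite, and $u\le v^{\sigma_*}$.

If $\sigma_*>0$, then \eqref{eq:point} occurs along a sequence $\sigma\uparrow\sigma_*$. Centering at $(t_\sigma,x_\sigma)$, we obtain a limit pair such that $u_\infty\le v_\infty^{\sigma_*}$, with a common value in $[\delta,1-\delta]$ at the origin. This pair lies in $\cF$, and $u_\infty=v_\infty^{\sigma_*}$ by the strong maximum principle. Again we contradict \eqref{eq:exclude}, so $\sigma_*=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cone}]
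Fix $s$ and $y$ with $|y|\le cs$, and let $\cF:=\{(u,u(\cdot+s,\cdot+y)):u\in\cE\}$. The tails are ordered because $1+|\lambda|^2\ge c|\lambda|$ on $\bar B_\alpha$. By (F2), no nonzero $u\in\cE$ is invariant under the shift $(s+\sigma,y)$ with $\sigma>0$. So Proposition~\ref{prop:slide} applies, and
\begin{equation}\label{eq:cone}
u(t+s,x+y)\ge u(t,x)\qquad\text{whenever }|y|\le cs.
\end{equation}
By \eqref{eq:growth} and (F2), a nonzero $u\in\cE$ increases from $0$ to $1$ at each $x$. The strong maximum principle gives $\partial_tu>0$. The remaining claims follow from \eqref{eq:cone}.
\end{proof}

The function $Z(t,x):=c(T_u(x)-t)$ measures how far a point lies ahead of the front.

\begin{lemma}\label{lem:decay}
There is $\kappa_0\in(\alpha,1)$ such that every nonzero $u\in\cE$ satisfies
\[
u\le Ce^{-\eta Z},\qquad 1-u\le Ce^{\eta Z},\qquad|u-h_u|\le Ce^{-\kappa_0Z}.
\]
\end{lemma}

\begin{proof}
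Fix $m<1$ with $2m>1+\alpha^2=c\alpha$, and let $\kappa_0:=2m/c$. By \eqref{eq:growth}, $u\le Ce^{-mZ/c}$. Since $T_u$ is $\frac1c$-Lipschitz,
\[
u(t-\sigma,x+y)^2\le Ce^{-\kappa_0(Z(t,x)+c\sigma-|y|)}.
\]
Insert this in \eqref{eq:duhamel}. The integral converges because $1+\kappa_0^2<c\kappa_0$, and we obtain the third bound.

If $-Z(t,x)$ is large, (F2) shows that $u$ is close to $1$ on a backward cylinder at $(t,x)$ with radius and duration comparable to $|Z|$. There $(\partial_t-\Delta)(1-u)\le\frac12f'(1)(1-u)$. Comparison with exponentials gives the second bound.
\end{proof}

\section{A sublinear heat equation on the sphere}\label{sec:sphere}

In this section, $\mu$ is a finite measure on $\bar B_\alpha$ and $h$ is given by \eqref{eq:h}. We use three equivalent time variables:
\[
t<0,\qquad\rho:=-ct,\qquad\tau:=\frac1{c\rho},\qquad\text{so that}\quad d\tau=\rho^{-2}dt.
\]
On the sphere of radius $\rho$, the tail equals
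\[
H(\rho,\theta):=h(t,\rho\theta)=\int e^{-\rho G}\,d\mu,\qquad G(\lambda,\theta):=\frac{1+|\lambda|^2}c-\lambda\cdot\theta .
\]
Let $\hat\lambda:=\lambda/|\lambda|$, chosen arbitrarily if $\lambda=0$. Since $G=\frac1c(\alpha-|\lambda|)(\beta-|\lambda|)+|\lambda|-\lambda\cdot\theta$,
\begin{equation}\label{eq:G}
G\asymp\alpha-\lambda\cdot\theta\asymp(\alpha-|\lambda|)+|\theta-\hat\lambda|^2,\qquad|\nabla_\theta G|^2\le CG.
\end{equation}

Let $p:=c/(2\alpha)=1/(1-\gamma)$, and let $a>0$ be the constant in Lemma~\ref{lem:corrector}. We study
\begin{equation}\label{eq:Y}
\partial_\tau Y=\Delta Y+(p-1)\frac{|\nabla Y|^2}{Y}+V\quad\text{on }\Sp,\qquad V:=a\alpha\rho^{2+\frac{d-1}{2p}}H.
\end{equation}
Equivalently, $M:=Y^p$ solves $\partial_\tau M=\Delta M+pVM^\gamma$. For positive continuous data $y$ at a time $\sigma>0$ there is a unique positive solution, which we denote by $\cR_{\tau,\sigma}y$. For $y\ge0$ we take the decreasing limit of $\cR_{\tau,\sigma}(y+\eps)$. The same definitions apply to any locally Lipschitz source $V\ge0$. Norms $\|\cdot\|_p$ are taken over $\Sp$.

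\begin{lemma}\label{lem:flow}
The solution of \eqref{eq:Y} is increasing, homogeneous of degree one, and subadditive in the pair $(y,V)$. Its norm $\|Y(\tau)\|_p$ is nondecreasing. Two solutions with sources $V_1$ and $V_2$ satisfy
\begin{equation}\label{eq:contraction}
\|(Y_1-Y_2)_+(\tau)\|_p\le\|(Y_1-Y_2)_+(\sigma)\|_p+\int_\sigma^\tau\|(V_1-V_2)_+\|_p\,d\tau'.
\end{equation}
\end{lemma}

\begin{proof}
The map $(Y,\xi)\mapsto|\xi|^2/Y$ is convex and homogeneous of degree one. So the sum of two solutions is a supersolution for the sum of the sources, and the first claim follows by comparison. Next,
\begin{equation}\label{eq:mass}
\frac{d}{d\tau}\int M=p\int VM^\gamma ,
\end{equation}
so $0\le\frac d{d\tau}\|Y\|_p\le\|V\|_p$. Finally, $Y_1\le Y_2+Y_3$, where $Y_3$ has data $(Y_1-Y_2)_+(\sigma)$ and source $(V_1-V_2)_+$.
\end{proof}

We define the purely forced and the unforced solutions
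\[
F_\mu(\tau):=\lim_{\sigma\downarrow0}\cR_{\tau,\sigma}0,\qquad L_\nu(\tau):=(e^{\tau\Delta}\nu)^{1/p}.
\]
The first limit is increasing and may be infinite. Lemma~\ref{lem:flow} gives
\begin{equation}\label{eq:sandwich}
\max\big\{(e^{(\tau-\sigma)\Delta}y^p)^{1/p},\ \cR_{\tau,\sigma}0\big\}\le\cR_{\tau,\sigma}y\le(e^{(\tau-\sigma)\Delta}y^p)^{1/p}+F_\mu(\tau).
\end{equation}

\begin{proposition}\label{prop:admissible}
The norm $\|F_\mu(\tau)\|_p$ is finite for some, and then for all, $\tau>0$ if and only if $\mu$ is admissible. In that case $\|F_\mu(\tau)\|_p\to0$ as $\tau\to0$.
\end{proposition}

\begin{proof}
By \eqref{eq:contraction}, finiteness does not depend on $\tau$, so we take $\tau=1/c$. If $F_\mu$ is finite, \eqref{eq:mass} and monotone convergence give $\|F_\mu(\tau)\|_p^p=p\int_0^\tau\!\int VF_\mu^{p-1}$. This proves the last claim.

By \eqref{eq:mass}, the mass gained by a solution $M$ during $[\sigma,1/c]$ is a constant multiple of
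\begin{equation}\label{eq:gain}
\int\!\!\int_1^{1/(c\sigma)}J[M]\,d\rho\,d\mu(\lambda),\qquad J[M]:=\rho^{\frac{(d-1)(1-\gamma)}2}\int_\Sp e^{-\rho G}M^\gamma\,d\theta.
\end{equation}
Write $\Omega(\lambda,\rho):=\{\theta:\rho(\alpha-\lambda\cdot\theta)\le1\}$.

Suppose $F_\mu$ is finite and let $\pi$ be a probability measure. By \eqref{eq:sandwich}, the solution with data $L_\pi(\sigma)$ lies between $L_\pi$ and $L_\pi+F_\mu$. Letting $\sigma\to0$, we see that $\iint J[e^{\tau\Delta}\pi]\,d\rho\,d\mu$ is bounded independently of $\pi$. If $\Omega(\lambda,\rho)$ is nonempty, \eqref{eq:G} shows that it lies in a cap of radius $C\rho^{-1/2}$ on which $\rho G\le C$. On that cap, $e^{\tau\Delta}\pi\ge\eta\rho^{(d-1)/2}\pi(\Omega(\lambda,\rho))$. Hence $J[e^{\tau\Delta}\pi]\ge\eta\,\pi(\Omega(\lambda,\rho))^\gamma$, and $\cK(\mu)<\infty$.

Conversely, let $M:=(\cR_{\tau,\sigma}0)^p$ and suppose that $m:=\int M(1/c)>0$. By \eqref{eq:mass},
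\[
\pi:=\frac pm\Big(\int_\sigma^{1/c}VM^\gamma\,d\tau\Big)\,d\theta
\]
is a probability measure. By \eqref{eq:G}, $\int e^{-\rho G}d\theta\le C\rho^{-(d-1)/2}$ and $G(\lambda,\theta)\le2G(\lambda,\theta')+C|\theta-\theta'|^2$. The latter implies that $e^{\tau'\Delta}e^{-\rho G}\le Ce^{-\eta\rho G}$ for $0\le\tau'\le\tau$. H\"older's inequality and Duhamel's formula now give
\[
J[M]\le C\Big(\int e^{-\rho G}M\,d\theta\Big)^\gamma\le C\Big(m\int e^{-\eta\rho G}\,d\pi\Big)^\gamma\le Cm^\gamma\sum_{j\ge1}e^{-\eta j}\,\pi\big(\Omega(\lambda,\rho/j)\big)^\gamma .
\]
Inserting this in \eqref{eq:gain}, we find $m\le Cm^\gamma\cK(\mu)$. Thus $\|F_\mu(1/c)\|_p\le C\cK(\mu)$.
\end{proof}

\section{Motion of the front}\label{sec:front}

Fix a nonzero $u\in\cE_0$, and let $h$, $H$, and $\cR$ be associated with $\mu_u$. By \eqref{eq:L1}, the mass of $\mu_u$ is at most $C$. In polar coordinates $x=r\theta$, we set
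\[
\zeta:=\rho-r,\qquad X_u(r,\theta):=-cT_u(r\theta)-r\le0,\qquad\text{so that}\quad Z=\zeta-X_u .
\]
We also define
\[
Y_u(\tau,\theta):=\rho^{\frac{d-1}{2p}}e^{\alpha X_u(\rho,\theta)},
\]
and we write $Y_u$ as a function of $\rho$ when convenient. The measure $\nu_u$ in \eqref{eq:data} is the limit of $Y_u^p\,d\theta$ as $\tau\to0$.

Since $|r\theta-r'\theta'|^2=(r'-r)^2+rr'|\theta-\theta'|^2$, the Lipschitz bound on $T_u$ gives
\begin{equation}\label{eq:mono}
X_u(r,\theta)\ge X_u(r',\theta')-\frac{rr'|\theta-\theta'|^2}{2(r'-r)}\qquad\text{for }r<r'.
\end{equation}
In particular, $X_u$ is nonincreasing in $r$. Moreover, $h(T_u(x),x)\le C$ and $\partial_th\ge h$, so
\begin{equation}\label{eq:HX}
H(r,\theta)\le Ce^{X_u(r,\theta)/c}.
\end{equation}

The goal of this section is to show that $Y_u$ nearly solves \eqref{eq:Y}, uniformly in $u$.

\begin{proposition}\label{prop:front}
There is $\tau_*(f,d)>0$ such that for all $u\in\cE_0$ and $0<\sigma\le\tau\le\tau_*$,
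\[
\|Y_u(\tau)\|_p\le C\qquad\text{and}\qquad\|Y_u(\tau)-\cR_{\tau,\sigma}Y_u(\sigma)\|_p\le\frac C{|\log\tau|}.
\]
\end{proposition}

This follows from an estimate on a single dyadic scale. Let $\cM(s):=1+\|Y_u|_{\rho=s}\|_p$.

\begin{lemma}\label{lem:step}
For $s\ge s_0(f,d)$, there is a positive solution $Y$ of \eqref{eq:Y} such that
\[
\|Y_u-Y\|_p\le\frac{C\cM(s)}{\log^2s}\qquad\text{for }2s\le\rho\le4s.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:front}]
The case $u=0$ is trivial. Because $\|Y\|_p$ is nondecreasing in $\tau$, Lemma~\ref{lem:step} gives $\cM(4s)\le\cM(2s)+C\cM(s)/\log^2s$. Also $\cM(s)\le Cs^C$, since $X_u\le0$. The factors $\log^{-2}s$ are summable over dyadic $s$, so $\cM(s)\le C$ for $s\ge s_0$. We then add the errors over dyadic intervals, using \eqref{eq:contraction}.
\end{proof}

For the rest of the section, $s$ is large and
\[
N:=\log^2s,\qquad D:=s^{-1}\nabla_\theta,\qquad\tilde H:=H+e^{-cN}.
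\]
We work in the shell $s\le\rho\le6s$, $-3N^3\le\zeta\le N^2$. There $he^{\alpha\zeta}=\int e^{-\rho G+\zeta(\alpha-\lambda\cdot\theta)}d\mu$. Splitting this integral and that defining $H$ according to whether $\rho G\le N^4$, and using \eqref{eq:G}, we find
\begin{equation}\label{eq:Hreg}
|he^{\alpha\zeta}-H|\le s^{-0.9}\tilde H,\qquad|\partial_t^iD^j\log\tilde H|\le C_{ij}\big(N^2s^{-1/2}\big)^{2i+j}\quad(i+j\ge1).
\end{equation}

\subsection{Barriers}
Let $\cL:=\partial_z^2+c\partial_z+f'(\phi)$. We use two correctors. The first is $\psi_0:=-z\phi'/2$, which satisfies $\cL\psi_0=-\phi''-\frac c2\phi'$. The second is the function $\psi$ from Lemma~\ref{lem:corrector}, which satisfies $\cL\psi=a|\phi'|$ and $\psi\sim e^{-\alpha z}$ at $+\infty$.

Let $\omega$ be smooth and nonincreasing, equal to $1$ for $z\le0$ and to $e^{-(\alpha+N^{-3})z}$ for $z\ge1$, with $C^2$ norm bounded independently of $s$. Then $\omega\asymp e^{-\alpha z_+}$ for $z\le6N^3$. Since $f'(1)<0$ and $\alpha+N^{-3}\in(\alpha,\beta)$, there is $\eta_1>0$ such that
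\begin{equation}\label{eq:omega}
\cL\omega\le-2\eta_1N^{-3}\omega+C|\phi'|.
\end{equation}
Given an initial time $t_0$ in the shell and a constant $K$, let
\[
q(t):=N^{-5}e^{-\eta_1(t-t_0)/N^3}+s^{-3/2},\qquad\Sigma(t):=K\int_{t_0}^tq\le CKN^{-2}.
\]
Given functions $\Xi(t,\theta)$ and $E(t,\theta)$, we write $Q:=\rho^{-2}|\nabla_\theta\Xi|^2$ and
\begin{gather*}
\cQ[\Xi,E]:=\partial_t\Xi-\frac{d-1}\rho-\rho^{-2}\Delta_\theta\Xi-\frac c2Q-aE,\\
U^\pm[\Xi,E]:=\phi(z)+Q\psi_0(z)+E\psi(z)\pm q\,\omega(z),\qquad z:=\zeta-\Xi\mp\Sigma.
\end{gather*}

\begin{lemma}\label{lem:barrier}
There is $K(f,d)$ such that the following holds for large $s$. Let $t\ge t_0$. Suppose that at $(t,\theta)$ we have $|\Xi|\le2N^3$ and $\pm\cQ[\Xi,E]\ge0$, as well as
\begin{equation}\label{eq:slow}
\begin{aligned}
|\partial_t^iD^j\Xi|&\le s^{-0.45(2i+j)}&&(1\le2i+j\le3),\\
|\partial_t^iD^jE|&\le s^{-0.45(2+2i+j)}&&(2i+j\le2).
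\end{aligned}
\end{equation}
Then $\pm\cP U^\pm\ge0$ at all points of the shell with these values of $t$ and $\theta$.
\end{lemma}

\begin{proof}
We have
\[
\partial_tz=-c-\partial_t\Xi\mp Kq,\qquad|\nabla z|^2=1+\frac{|\nabla_\theta\Xi|^2}{r^2},\qquad\Delta z=-\frac{d-1}r-\frac{\Delta_\theta\Xi}{r^2}.
\]
Replacing $r$ by $\rho$ causes a relative error $O(N^3/s)$. Hence
\[
\cP[\phi(z)]=|\phi'|\Big(\partial_t\Xi\pm Kq-\frac{d-1}\rho-\rho^{-2}\Delta_\theta\Xi\Big)-Q\phi''+O(s^{-1.8})\,\omega .
\]
The other three terms of $U^\pm$ contribute $-Q\cL\psi_0-E\cL\psi\pm(q'\omega-q\cL\omega)$, along with three kinds of error:
\begin{itemize}
\item the Taylor remainder of $f$;
\item products of $Q$, $E$, or $q$ with $\partial_tz+c$, $|\nabla z|^2-1$, or $\Delta z$;
\item terms with derivatives of $Q$ and $E$.
\end{itemize}
Since $Q$ and $E$ do not depend on $r$, their gradients pair only with the angular part of $\nabla z$. So by \eqref{eq:slow}, all errors are $O\big(s^{-1.8}+Ks^{-0.9}q+Kq^2\big)\omega$. This is $o(N^{-3}q)\omega$, because $s^{-3/2}\le q\le2N^{-5}$. Using \eqref{eq:omega} and $q'\ge-\eta_1N^{-3}q$, we conclude that
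\[
\pm\cP U^\pm\ge|\phi'|\big(\pm\cQ+(K-C)q\big)+(\eta_1-o(1))N^{-3}q\,\omega .
\]
It suffices to take $K\ge C$.
\end{proof}

When \eqref{eq:slow} holds, (F1) and Lemma~\ref{lem:corrector} also give the following for $|z|\le6N^3$:
\begin{equation}\label{eq:Ufacts}
\begin{gathered}
|Q\psi_0+E\psi|\le Cs^{-0.9}\omega,\qquad U^-\le1-s^{-3/2},\\
\pm\big(U^\pm-Ee^{-\alpha z}\big)\ge\eta s^{-3/2}e^{-\alpha z}\quad\text{if }z\ge N^2/2 .
\end{gathered}
\end{equation}

\subsection{One dyadic step}
We know nothing about the regularity of the front on large scales. The monotonicity \eqref{eq:mono} replaces this information: it traps the front between two smooth graphs of nearly equal mass.

\begin{proof}[Proof of Lemma~\ref{lem:step}]
We write $\cM:=\cM(s)$ and $\ell:=s^{0.98}$.

\medskip\noindent\emph{Step 1: Initial data.}
The function $X:=\max\{X_u,-N\}$ also satisfies \eqref{eq:mono}. Its mass $m(r):=\int e^{cX(r,\theta)/2}d\theta$ is nonincreasing, and $s^{(d-1)/2}m(s)\le C\cM^p$. By the pigeonhole principle, there is an interval $[\rho_0-3\ell,\rho_0+3\ell]\subset[5s,6s]$ across which $m$ drops by at most $Cs^{-0.02}m(s)$. Let $t_0:=-\rho_0/c$.

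Let $\Xi_0^\pm$ be a mollification of $X(\rho_0\mp2\ell,\cdot)\pm s^{-0.01}$ over caps of radius $s^{-0.52}$. For points in such a cap and radii that differ by $\ell$, the loss in \eqref{eq:mono} is $O(s^{-0.02})$. Therefore
\begin{equation}\label{eq:trap}
X(\rho_0+3\ell)-2s^{-0.01}\le\Xi_0^-\le X(\rho_0+\ell)\le X(\rho_0-\ell)\le\Xi_0^+\le X(\rho_0-3\ell)+2s^{-0.01}.
\end{equation}
Let $y^\pm:=\rho_0^{(d-1)/(2p)}e^{\alpha\Xi_0^\pm}$. Since $(y^+-y^-)^p\le(y^+)^p-(y^-)^p$, we have
\begin{equation}\label{eq:close}
\|y^+-y^-\|_p\le Cs^{-0.01/p}\cM .
\end{equation}

\medskip\noindent\emph{Step 2: The phases.}
Let $\chi:=\exp\big(-2N\vartheta(\frac{\rho_0-\rho}\ell)\big)$, where $\vartheta$ is smooth and nonincreasing, $\vartheta(0)=1$, and $\vartheta=0$ on $[1,\infty)$. Put $H^+:=\tilde H$ and $H^-:=\chi\tilde H$. For $s\le\rho\le\rho_0$, let $\Xi^\pm$ solve
\begin{equation}\label{eq:phase}
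\cQ[\Xi^\pm,E^\pm]=0,\qquad E^\pm:=H^\pm e^{-\alpha\Xi^\pm},
\end{equation}
with data at $t_0$ given by
\[
e^{\alpha\Xi^+}=e^{\alpha\Xi_0^+}+\ell\tilde H\qquad\text{and}\qquad\Xi^-=\Xi_0^-.
\]
Equivalently, $Y^\pm:=\rho^{(d-1)/(2p)}e^{\alpha\Xi^\pm}$ solves \eqref{eq:Y} with $H^\pm$ in place of $H$. Comparison with functions of time gives $-N-1\le\Xi^\pm\le C\log s$.

Set $\eps:=s^{-0.47}$. We claim that
\begin{equation}\label{eq:phasereg}
|\partial_t^iD^j\Xi^\pm|\le C_{ij}\eps^{2i+j}\quad(i+j\ge1),\qquad|\partial_t^iD^jE^\pm|\le C_{ij}\eps^{2+2i+j}.
\end{equation}
By construction and \eqref{eq:Hreg}, the initial data and $\log H^\pm$ obey the first of these bounds, and $E^\pm(t_0)\le\eps^2$. If $\partial$ is a rotational derivative, then $\partial\Xi^\pm$ solves a drift-diffusion equation with right side $aE^\pm(\partial\log H^\pm-\alpha\,\partial\Xi^\pm)$. The maximum principle gives $|D\Xi^\pm|\le C\eps$. Next,
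\begin{equation}\label{eq:logE}
(\partial_t-\rho^{-2}\Delta_\theta)\log E^\pm\le(\partial_t-\rho^{-2}\Delta_\theta)\log H^\pm-a\alpha E^\pm,
\end{equation}
so $E^\pm\le C\eps^2$. Now rescale $t$ by $\eps^{-2}$ and $s\theta$ by $\eps^{-1}$. Then $\Xi^\pm$ has bounded gradient and solves a uniformly parabolic equation with bounded right side. Local $L^q$ and Schauder estimates, up to the initial time, yield \eqref{eq:phasereg}.

For $\rho\le\rho_0-\ell$, the first term on the right of \eqref{eq:logE} is at most $CN^4/s$. It follows that $E^-\le CN^4/s$ at $\rho_1:=\rho_0-s/N^4$. By \eqref{eq:Hreg}, $\tilde H$ changes by a bounded factor between $\rho_1$ and $\rho_0$. Hence
\begin{equation}\label{eq:lost}
\ell s^{\frac{d-1}{2p}}\tilde H(\rho,\theta)\le s^{-0.01}\,Y^-|_{\rho_1}(\theta)\qquad\text{for }\rho_1\le\rho\le\rho_0 .
\end{equation}

\medskip\noindent\emph{Step 3: The profile at time $t_0$.}
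Let $A:=(\log s)^{1/10}$, so that $e^{-\eta A}$ is smaller than any power of $1/N$. We claim that in the shell, at time $t_0$,
\begin{equation}\label{eq:profile}
u\le\phi(\zeta-\Xi_0^+)+e^{-A^2},\qquad\text{and}\qquad u\ge\phi(\zeta-\Xi_0^-)-e^{-A^2}\quad\text{if }\Xi_0^-(\theta)>-N.
\end{equation}
Fix $\theta$. By \eqref{eq:cone}, $v(\rho,\zeta):=u(-\rho/c,(\rho-\zeta)\theta)$ is nonincreasing in $\rho$. The monotone function $\max\{X_u(\cdot,\theta),-3N\}$ oscillates by at most $s^{-1/2}$ on some interval $I\subset[\rho_0-\ell,\rho_0]$ of length $10N^3$. If $\rho'$ is the midpoint of $I$, then $v(\rho_0,\cdot)\le v(\rho',\cdot)$.

Suppose first that $X_u\le-2N$ on $I$. Lemma~\ref{lem:decay} gives $v(\rho',\zeta)\le Ce^{-\eta N}$ for $\zeta\ge-3N/2$. For $\zeta\le-3N/2$, we have $\phi(\zeta-\Xi_0^+)\ge1-Ce^{-\eta N}$. So the upper bound holds.

Otherwise, $X_u$ itself oscillates by at most $s^{-1/2}$ on $I$. Choose $r'\in I$ with $\rho'-r'=X_u(r',\theta)=:X'$. We apply Lemma~\ref{lem:align} at $r'\theta$ with $e=-\theta$ and $R=(\log s)^{1/4}$. Using Lemma~\ref{lem:decay} where $|\zeta-X'|\ge\eta R$, we obtain
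\[
|v(\rho',\zeta)-\phi(\zeta-X')|\le Ce^{-\eta R}\le e^{-A^2}
\]
throughout the shell. Since $X'\le\Xi_0^+$ by \eqref{eq:trap}, the upper bound follows.

For the lower bound, we argue in the same way with $I\subset[\rho_0,\rho_0+\ell]$. There $X_u\ge\Xi_0^->-N$, so only the second case occurs.

\medskip\noindent\emph{Step 4: The upper barrier.}
Let $U^+:=U^+[\Xi^+,E^+]$. It is a supersolution by Lemma~\ref{lem:barrier}. We check that $u\le U^+$ on the parabolic boundary of the shell.

At $t_0$ and for $z\le A$, this follows from \eqref{eq:profile} and \eqref{eq:Ufacts}, because $e^{-A^2}\ll N^{-5}\omega(z)$. At $t_0$ and for $z\ge A$, \eqref{eq:trap} gives $Z\ge z$. Since $E^+(t_0)\le1/\ell$, Lemma~\ref{lem:decay} and \eqref{eq:Hreg} yield
\[
u\le h+Ce^{-\kappa_0z}\le C(\ell^{-1}+e^{-\eta A})\,\omega(z)\le U^+.
\]
At $\zeta=-3N^3$, we have $U^+\ge1$. At $\zeta=N^2$, we have $Z\ge N^2$ and $z=N^2+O(N)$. Hence
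\[
u\le(1+s^{-0.9})\tilde He^{-\alpha\zeta}+Ce^{-\kappa_0N^2}\le(E^++Cs^{-1.8})e^{-\alpha z}\le U^+
\]
by \eqref{eq:Ufacts}. We conclude that $u\le U^+$ in the shell for $t\ge t_0$.

\medskip\noindent\emph{Step 5: The lower barrier.}
Because of the truncations in $X$ and $\tilde H$, we can only use $\Xi^-$ on the set
\[
\cO:=\{(t,\theta):Y^-\ge e^{-\alpha N/2}\}.
\]
We first prove a rough bound:
\begin{equation}\label{eq:rough}
X_u(r,\theta)\ge-CN\qquad\text{if }(t,\theta)\in\cO\text{ and }r\le\rho+3N^3.
\end{equation}
Consider the cap about $\theta$ whose squared radius is $C_1N(\rho_0-\rho+\ell)/s^2$. Suppose that on this cap $\Xi_0^-\le-N$, and $H\le e^{-cN}$ at all times in $[t_0,t]$. Since $Y^-\le s^C$, Duhamel's formula for $(Y^-)^p$ then gives
\[
Y^-(t,\theta)^p\le s^C\big(e^{-cN/2}+e^{-\eta C_1N}\big).
\]
For large $C_1$ this is less than $e^{-cN/4}$, which contradicts $(t,\theta)\in\cO$. So the cap contains a point $\theta'$ of one of two kinds.
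\begin{itemize}
\item If $\Xi_0^-(\theta')>-N$, then $X_u(\rho_0+\ell,\theta')>-N$ by \eqref{eq:trap}.
\item If $H(\rho',\theta')>e^{-cN}$ for some $\rho'\in[s,6s]$, then H\"older's inequality gives $H(7s,\theta')\ge e^{-CN}$. So $X_u(7s,\theta')\ge-CN$ by \eqref{eq:HX}.
\end{itemize}
In either case, \eqref{eq:mono} implies \eqref{eq:rough}.

We now bend the phase backward near the edge of $\cO$. Define
\[
B:=\frac{N^3e^{-\alpha N/2}}{Y^-},\qquad\underline\Xi:=\Xi^--B,\qquad\underline E:=(1+\alpha B)E^- .
\]
On $\cO$ we have $B\le N^3$, so \eqref{eq:phasereg} implies \eqref{eq:slow} for this pair. Using \eqref{eq:phase}, we compute
\[
\cQ[\underline\Xi,\underline E]=\alpha B\Big(\alpha-\frac c2(1+\alpha B)\Big)\rho^{-2}|\nabla_\theta\Xi^-|^2\le0 .
\]
So $U^-:=U^-[\underline\Xi,\underline E]$ is a subsolution in the part of the shell over $\cO$. Also $\underline Ee^{\alpha\underline\Xi}\le\tilde H$, since $1+\alpha B\le e^{\alpha B}$. We check that $U^-\le u$ on the parabolic boundary of this compact region.

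\emph{At time $t_0$.} Here $\Xi_0^->-N$. For $z\le A$ we use \eqref{eq:profile} and \eqref{eq:Ufacts}. For $z\ge A$ we have $U^-\le0$.

\emph{Where $\zeta\le-N^2$.} By \eqref{eq:rough} and Lemma~\ref{lem:decay}, $u\ge1-Ce^{-\eta N^2}\ge U^-$.

\emph{The remaining points.} At these, either $\zeta=N^2$, or $B=N^3$ and $|\zeta|\le N^2$. In both cases $z\ge N^2/2$, so \eqref{eq:Ufacts} gives
\begin{equation}\label{eq:Uminus}
U^-\le(\underline E-\eta s^{-3/2})e^{-\alpha z}.
\end{equation}
We may assume that the right side is positive. Then $E^-\ge s^{-2}$, and hence $\tilde H\ge E^-e^{\alpha\Xi^-}\ge e^{-N}$. By Lemma~\ref{lem:decay} and \eqref{eq:Hreg},
\begin{equation}\label{eq:inner}
u\ge(1-3s^{-0.9})\tilde He^{-\alpha\zeta}\qquad\text{at }\zeta=N^2 .
\end{equation}
Since $\tilde He^{-\alpha\zeta}\ge\underline Ee^{-\alpha z}$ and $\underline E\le s^{-0.9}$, \eqref{eq:Uminus} and \eqref{eq:inner} settle the case $\zeta=N^2$.

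In the other case, $z\ge N^3/2$, so $U^-\le e^{-\alpha N^3/2}$. Keep $x$ fixed and go back in time until $\zeta=N^2$. This decreases $u$ and changes $\tilde H$ by a bounded factor, so the proof of \eqref{eq:inner} still applies. Thus $u\ge e^{-CN^2}\ge U^-$.

We conclude that $U^-\le u$ over $\cO$.

\medskip\noindent\emph{Step 6: Conclusion.}
Let $2s\le r\le\rho_1$, and evaluate the barriers at $x=r\theta$ at the times when $\zeta=\Xi^\pm|_{\rho=r}\pm1/N$. Recall that $\Sigma\le CN^{-2}$, $q\le2N^{-5}$, and $|\partial_t\Xi^\pm|\le C\eps^2$. We find $U^+<\frac12$ at the first time. If $Y^-|_{\rho=r}\ge e^{-\alpha N/4}$, then $B$ is negligible and $U^->\frac12$ at the second. Therefore
\begin{equation}\label{eq:twosided}
e^{-\alpha/N}Y^--e^{-\alpha N/4}\le Y_u\le e^{\alpha/N}Y^+\qquad\text{for }2s\le\rho\le\rho_1 .
\end{equation}
By \eqref{eq:mono}, $\|Y_u\|_p\le C\cM$ in this range. Hence $\|Y^-\|_p\le C\cM$ there as well.

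Let $Y$ solve \eqref{eq:Y} with data $y^-$ at $\rho_0$. We compare $Y^\pm$ with $Y$ by \eqref{eq:contraction}. The difference $y^+-y^-$ is bounded by \eqref{eq:close}. The term $\ell\tilde H$ in the data of $Y^+$ and the cutoff $\chi$ in the source of $Y^-$ are bounded by \eqref{eq:lost}. The term $e^{-cN}$ in $\tilde H$ contributes at most $s^Ce^{-cN}$. Thus
\[
\|Y^\pm-Y\|_p\le Cs^{-0.01/p}\cM,
\]
and the lemma follows from \eqref{eq:twosided}.
\end{proof}

\section{Uniqueness}\label{sec:unique}

\subsection{The front measure}
For functions of $(\tau,\theta)$, we write $Y_1\preceq Y_2$ if $\|(Y_1-Y_2)_+(\tau)\|_p\le C/|\log\tau|$ for all $\tau\le\tau_*$. In this section the constant depends only on $f$ and $d$. The relation is therefore preserved by pointwise limits. Note that if $u_n\to u$ in $\cE_0$, then $T_{u_n}\to T_u$ by Proposition~\ref{prop:cone}, and so $Y_{u_n}\to Y_u$ pointwise.

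\begin{proposition}\label{prop:trace}
For every $u\in\cE$, the measure $\mu_u$ is admissible, the limit $\nu_u$ exists and is finite, and Theorem~\ref{thm:main}(ii) holds. If $u,v\in\cE_0$, then
\begin{equation}\label{eq:three}
F_{\mu_u}\preceq Y_u,\qquad L_{\nu_u}\preceq Y_u,\qquad Y_u\preceq F_{\mu_u}+L_{\nu_u},
\end{equation}
and
\begin{equation}\label{eq:order}
h_u\le h_v\text{ and }\nu_u\le\nu_v\quad\Longrightarrow\quad Y_u\preceq Y_v .
\end{equation}
\end{proposition}

\begin{proof}
A time shift multiplies $Y_u$ by a constant and $\mu_u$ by a factor bounded above and below. So we may assume $u\in\cE_0$.

By Proposition~\ref{prop:front}, $Y_u(\sigma)^p\,d\theta$ has a finite weak limit $\nu$ along some sequence $\sigma\to0$. Apply \eqref{eq:sandwich} with $y=Y_u(\sigma)$, use Proposition~\ref{prop:front}, and pass to the limit. This gives \eqref{eq:three} with $\nu$ in place of $\nu_u$. By the first relation and Proposition~\ref{prop:admissible}, $\mu_u$ is admissible and $\|F_{\mu_u}(\tau)\|_p\to0$. By the other two,
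\begin{equation}\label{eq:strong}
\|Y_u(\tau)-L_\nu(\tau)\|_p\to0\qquad\text{as }\tau\to0 .
\end{equation}
Hence $\|Y_u^p-e^{\tau\Delta}\nu\|_1\to0$, and $\nu_u=\nu$ exists.

Under the hypothesis of \eqref{eq:order}, \eqref{eq:strong} gives $\|(Y_u-Y_v)_+(\sigma)\|_p\to0$. The sources are ordered, so \eqref{eq:contraction} and Proposition~\ref{prop:front} imply $Y_u\preceq Y_v$.

The rule for translates is clear for $\mu_u$, and for $\nu_u$ when $x_0=0$. Let $\tilde u:=u(\cdot,\cdot+x_0)$ and write $r\theta+x_0=r'\theta'$. Then $r'=r+\theta\cdot x_0+O(1/r)$ and $|\theta'-\theta|=O(1/r)$. Also $X_{\tilde u}(r,\theta)=X_u(r',\theta')+r'-r$. By \eqref{eq:mono}, uniformly in $\theta$,
\[
X_u(r+\sqrt r,\theta)-o(1)\le X_{\tilde u}(r,\theta)-\theta\cdot x_0\le X_u(r-\sqrt r,\theta)+o(1).
\]
Therefore $\nu_{\tilde u}=e^{c\theta\cdot x_0/2}\nu_u$.
\end{proof}

\subsection{Solutions with vanishing data}
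We need a supersolution that describes a hole closing slightly faster than $c$. We include a tail for later use.

\begin{lemma}\label{lem:hole}
Let $c<c_2<c_3$. Let $h$ be given by \eqref{eq:h} for a finite measure, possibly zero, with compact support in $\bar B_\alpha\cap\{1+|\lambda|^2>c_3|\lambda|\}$. There are positive constants $\delta,\eps,\Lambda,R,t_1$ such that, with $\Phi:=(1+\delta)\phi_{c_2}$,
\[
\underline u:=(h-\Lambda h^{1+\eps})_+
\]
is a subsolution with values in $[0,1]$, and
\[
\bar u:=\min\Big\{1,\ \Phi\big(-c_3t-\sqrt{R^2+|x|^2}\big)+h+\Lambda h^{1+\eps}\Big\}
\]
is a supersolution for $t\le-t_1$.
\end{lemma}

\begin{proof}
Constants in this proof depend on the data of the lemma. Fix $\eps\in(0,1)$ with $(1+\eps)\alpha^2<1$. Since $|\nabla h|\le\alpha h$, we have $(\partial_t-\Delta-1)h^{1+\eps}\ge\eta h^{1+\eps}$. For large $\Lambda$, it follows that $\underline u$ is a subsolution, and that $b:=h+\Lambda h^{1+\eps}$ is a supersolution where $h$ is small.

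We need only consider the region $\{\Phi\le1\}$. There
\[
\Phi''+c_3\Phi'+f(\Phi)=-(c_3-c_2)|\Phi'|+f(\Phi)-(1+\delta)f(\phi_{c_2}).
\]
The last difference is nonpositive where $\phi_{c_2}$ is near $1$, and is $O(\delta|\Phi'|)$ elsewhere. So for small $\delta$ the right side is at most $-\eta\Phi$. Also $|\Phi'|+|\Phi''|\le C\Phi$ in this region.

Let $z$ denote the argument of $\Phi$. Then $|\Delta z|\le d/R$, so
\[
\cP[\Phi(z)]\ge(\eta-C/R)\Phi+\Phi''(1-|\nabla z|^2).
\]
For large $z$ we have $\Phi''\ge0$. For bounded $z$, $|\nabla z|\to1$ as $t\to-\infty$. Taking $R$ and then $t_1$ large, we obtain $\cP[\Phi(z)]\ge\frac\eta2\Phi$.

By the condition on the support, $h\to0$ uniformly on $\{\Phi(z)\le1\}$ as $t\to-\infty$. Since $|f(\Phi+b)-f(\Phi)-f(b)|\le C\Phi b$, the sum $\Phi+b$ is a supersolution there once $t_1$ is large.
\end{proof}

\begin{lemma}\label{lem:null}
If $u\in\cE$ satisfies $\mu_u=0$ and $\nu_u=0$, then $u=0$.
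\end{lemma}

\begin{proof}
Suppose $u\ne0$, and let $w$ be any translate of $u$ with $T_w(0)=0$. By Proposition~\ref{prop:trace}, $Y_w\preceq0$. Integrating \eqref{eq:mono} over a cap of radius $r^{-1/2}$, we find
\[
e^{cX_w(2r,\theta)/2}\le C\,\|Y_w|_{\rho=r}\|_p^p .
\]
So there is $r_0>1$, independent of $w$, such that $X_w(r_0,\cdot)\le-1$. In other words, $cT_u(y)\ge cT_u(x)-r_0+1$ whenever $|x-y|=r_0$. Chaining these inequalities gives $T_u(x)\ge-|x|/c_4-C_u$ for some $c_4>c$. We may decrease $c_4$ so that $\kappa_0c/c_4\ge\alpha$. Since $h_u=0$, Lemma~\ref{lem:decay} yields
\[
u(-s,x)\le\min\big\{1,\ C_ue^{-\alpha(c_4s-|x|)}\big\}.
\]

Choose $c<c_2<c_3<c_4$, and let $\bar u$ be given by Lemma~\ref{lem:hole} with $h=0$. The profile $\Phi$ decays more slowly than $e^{-\alpha z}$. So for each fixed $\sigma$, we have $u(-s,\cdot)\le\bar u(-s-\sigma,\cdot)$ when $s$ is large. By comparison, $u(0,0)\le\bar u(-\sigma,0)$ for all $\sigma\ge t_1$. The right side tends to $0$ as $\sigma\to\infty$, a contradiction.
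\end{proof}

\subsection{Comparison}
We can now run the stable-compact argument a second time.

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
If $u\le v$, the data are ordered by \eqref{eq:data}. For the converse, let
\[
\cF:=\{(u,v)\in\cE\times\cE:h_u\le h_v\text{ and }\nu_u\le\nu_v\}.
\]
This set is translation-invariant by Proposition~\ref{prop:trace}.

To see that it is closed, let $(u_n,v_n)\in\cF$ converge to $(u,v)\in\cE\times\cE$. After a common time shift, all these solutions lie in $\cE_0$. Proposition~\ref{prop:tail} gives $h_u\le h_v$. By \eqref{eq:order}, $Y_{u_n}\preceq Y_{v_n}$ with a uniform constant. So $Y_u\preceq Y_v$, and hence $\nu_u\le\nu_v$.

Finally, let $(u,v)\in\cF$. If $v=0$, then $u$ has vanishing data. If $u=v^\sigma$ with $\sigma>0$, then
\[
e^\sigma h_v\le h_u\le h_v\qquad\text{and}\qquad e^{c^2\sigma/2}\nu_v=\nu_u\le\nu_v,
\]
so again $u$ has vanishing data. In both cases $u=0$ by Lemma~\ref{lem:null}. Thus \eqref{eq:exclude} holds, and Proposition~\ref{prop:slide} completes the proof.
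\end{proof}

In particular, the map $u\mapsto(\mu_u,\nu_u)$ is injective.

\section{Existence}\label{sec:exist}

We construct solutions by approximation. The following lemma prevents the approximations from converging to $1$.

\begin{lemma}\label{lem:proper}
Let $u_n\in\cE$ have data $(\mu_n,\nu_n)$. Suppose that the masses of $\mu_n$ and $\nu_n$ and the norms $\|F_{\mu_n}(\tau_*)\|_p$ are bounded. Then a common time shift brings all $u_n$ into $\cE_0$.
\end{lemma}

\begin{proof}
Otherwise $t_n:=T_{u_n}(0)\to-\infty$ along a subsequence. The translates $u_n^{t_n}$ converge, along a further subsequence, to some $u$ with $u(0,0)=\frac12$. Their data are at most $e^{t_n}(\mu_n,\nu_n)$. By Proposition~\ref{prop:tail}, \eqref{eq:three}, and the homogeneity of $F_\mu$, we have $h_u=0$ and $Y_u\preceq0$. This contradicts Lemma~\ref{lem:null}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
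It remains to realize a given pair $(\mu,\nu)$ with $\mu$ admissible. In Steps 2--4, we use Lemma~\ref{lem:proper} to pass to a subsequence $u_n\to u$ in $\cE$. We apply \eqref{eq:three} after a common backward time shift, which we suppress. Such a shift decreases the measures $\mu_n$ and multiplies all front measures by the same constant, so it does not affect the arguments. In each case, $\mu_u$ is the weak limit of $\mu_{u_n}$ by Proposition~\ref{prop:tail}.

\medskip\noindent\emph{Step 1: $\nu=0$ and $\mu$ has compact support in $B_\alpha$.}
Lemma~\ref{lem:hole} applies when $c_3$ is close to $c$. Solve the Cauchy problem with data $\underline u(-n)$ at time $-n$, and let $n\to\infty$. We obtain $u\in\cE$ with $\underline u\le u\le\bar u$ for $t\le-t_1$.

At time $-s$ and on $\{|y|\le cs\}$, $h$ is exponentially small in $s$, and
\[
|u-h|\le\Lambda h^{1+\eps}+Ce^{-\lambda_2(c_3s-|y|)},
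\]
where $\lambda_2$ is the decay rate of $\phi_{c_2}$. We have $1+\lambda_2^2<c_3\lambda_2$. The region $\{|y|\ge cs\}$ contributes $o(1)$ to $S_{t+s}[u(-s)](x)$ and to $S_{t+s}[h(-s)](x)$, because $2\alpha<2<c$. Hence $h_u=h$. Also $u<\frac12$ on $\{|x|\le c_3|t|-C\}$ for very negative $t$. So $X_u$ tends to $-\infty$ linearly in $r$, and $\nu_u=0$.

\medskip\noindent\emph{Step 2: $\nu=0$.}
Let $\mu_n$ be the image of $\mu$ under $\lambda\mapsto(1-\frac1n)\lambda$, and let $u_n$ have data $(\mu_n,0)$. Let $b\in[0,1]$. If $\lambda\cdot\theta\ge2\alpha^2/c$, then $G(b\lambda,\theta)\ge G(\lambda,\theta)$. Otherwise $G(b\lambda,\theta)\ge\eta$, by \eqref{eq:G}. The sources in \eqref{eq:Y} thus satisfy $V_n\le V+C_\mu$. By subadditivity,
\[
F_{\mu_n}\le F_\mu+C_\mu\tau .
\]
Lemma~\ref{lem:proper} applies, and \eqref{eq:three} gives $Y_u\preceq F_\mu+C_\mu\tau$ in the limit. Hence $u$ has data $(\mu,0)$.

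\medskip\noindent\emph{Step 3: $\nu=\sum_{j=1}^Jm_j\delta_{\theta_j}$ with distinct $\theta_j$.}
Here the constants in $\preceq$ may depend on $J$. The planar front $w_j:=\phi(b_j-ct-\theta_j\cdot x)$ has zero tail, since $\phi\le Ce^{-z}$ and $c>2$. Also $X_{w_j}=-b_j-\frac r2|\theta-\theta_j|^2$, so its front measure is $(4\pi/c)^{(d-1)/2}e^{-cb_j/2}\delta_{\theta_j}$. We choose $b_j$ so that this equals $m_j\delta_{\theta_j}$.

Let $c_n\downarrow c$ and $w_{n,j}:=\phi_{c_n}(b_j-c_nt-\theta_j\cdot x)$. By the uniqueness in (F1), $w_{n,j}\to w_j$. Since $c_n>c$, the data of $w_{n,j}$ have the form $(\mu_{n,j},0)$, and $\mu_{n,j}\to0$ by Proposition~\ref{prop:tail}. The measure $\mu_n:=\mu+\sum_j\mu_{n,j}$ is admissible, so Step 2 provides $u_n$ with data $(\mu_n,0)$. By \eqref{eq:three} and Lemma~\ref{lem:flow},
\[
Y_{w_{n,i}}\preceq F_{\mu_n}\preceq F_\mu+\sum_jY_{w_{n,j}}\qquad\text{for each }i.
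\]
So Lemma~\ref{lem:proper} applies. Using \eqref{eq:three} for $u_n$ and passing to the limit, we find
\[
\max_jY_{w_j}\preceq Y_u\preceq F_\mu+\sum_jY_{w_j}.
\]
As $\tau\to0$, the functions $Y_{w_j}$ concentrate at distinct points, so their sum and maximum differ by $o(1)$ in $L^p$. Hence $u$ has data $(\mu,\nu)$.

\medskip\noindent\emph{Step 4: General $\nu$.}
Let $\nu_n\to\nu$ weakly with $\nu_n$ finitely supported, and let $u_n$ have data $(\mu,\nu_n)$. Then $L_{\nu_n}\to L_\nu$ pointwise, and \eqref{eq:three} gives $L_\nu\preceq Y_u\preceq L_\nu+F_\mu$ in the limit. So $u$ has data $(\mu,\nu)$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:line}--\ref{cor:waves}]
The inner integral in $\cK(\mu)$ is at most $(\alpha-|\lambda|)^{-1}$. If $d=1$ and $\pi$ is uniform, it is at least $2^{-\gamma}(\alpha-|\lambda|)^{-1}$. This gives Corollary~\ref{cor:line}.

If $|\lambda|=\alpha$ and $\rho\ge1$, the set $\Omega(\lambda,\rho)$ in the definition of $\cK$ is a cap of radius comparable to $\rho^{-1/2}$. Taking $\pi$ uniform, we see that an admissible measure can charge $\partial B_\alpha$ only if $(d-1)\gamma>2$. Conversely, let $\mu$ be the uniform probability measure on $\partial B_\alpha$. For any $\pi$, Jensen's inequality and Fubini's theorem give
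\[
\int\pi(\Omega(\lambda,\rho))^\gamma\,d\mu\le\Big(\int\pi(\Omega(\lambda,\rho))\,d\mu\Big)^\gamma\le C\rho^{-(d-1)\gamma/2}.
\]
So $\mu$ is admissible when $(d-1)\gamma>2$. This gives Corollary~\ref{cor:dim}.

Corollary~\ref{cor:waves} follows from injectivity and Theorem~\ref{thm:main}(ii) with $x_0=\mathbf vt_0$.
\end{proof}

\section{Open problems}\label{sec:open}

The strict inequality $c>2$ supplies both the rate $\eta_0$ in Lemma~\ref{lem:stable} and the gap between $\alpha$ and $\beta$ in the barriers. Our proofs say nothing when $c=2$. As $c\downarrow2$, the exponent $\gamma$ vanishes and the critical dimension diverges.

\begin{question}
Let $f(u)=u(1-u)(1+bu)$. How does the parametrization in Theorem~\ref{thm:main} degenerate as $b\downarrow2$?
\end{question}

The map in Theorem~\ref{thm:main} is not continuous for the weak topologies. Indeed, Step 3 of Section~\ref{sec:exist} shows that mass can pass from $\mu$ to $\nu$ in a limit.

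\begin{question}
Given a convergent sequence in $\cE$, can one compute the front measure of the limit explicitly from the data of the sequence?
\end{question}

\appendix

\section{Two facts about the minimal front}\label{app}

The first fact determines the response of the front to the slow mode $e^{-\alpha z}$.

\begin{lemma}\label{lem:corrector}
There are $a>0$ and a function $\psi$ such that $\cL\psi=a|\phi'|$ and
\[
\psi(z)=e^{-\alpha z}\big(1+O(e^{-\eta z})\big)\ \text{ for }z\ge0,\qquad|\psi(z)|\le C(1+|z|)(1-\phi(z))\ \text{ for }z\le0.
\]
Moreover, $|\psi|+|\psi'|+|\psi''|\le Ce^{-\alpha z_+}$.
\end{lemma}

\begin{proof}
Since $\cL\phi'=0$, the function $\psi=a|\phi'|k$ solves the equation if
\[
k(z):=\int_0^z\frac{e^{-cy}}{\phi'(y)^2}\int_{-\infty}^ye^{cy'}\phi'(y')^2\,dy'\,dy .
\]
By (F1), $k'$ is bounded on $(-\infty,0]$. As $y\to+\infty$, the inner integral converges exponentially fast, because $2\beta>c$. Thus $k'$ is a positive multiple of $e^{(\beta-\alpha)z}$, up to an exponentially small relative error. The claims follow for a suitable $a>0$.
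\end{proof}

The second says that a front which moves at nearly the minimal speed has nearly the minimal profile.

\begin{lemma}\label{lem:align}
Let $u\in\cE$ be nonzero, $e\in\Sp$, and $R\ge R_0(f,d)$. If
\[
c\big(T_u(x+2e)-T_u(x)\big)\ge2-e^{-R^3},
\]
then $|u(T_u(x),x+ze)-\phi(z)|\le e^{-\eta R}$ for $|z|\le\eta R$.
\end{lemma}

\begin{proof}
We may assume $x=0$ and $T_u(0)=0$. By Proposition~\ref{prop:cone}, $W:=\partial_tu+c\,\partial_eu$ is a nonnegative solution of the linearized equation. Moreover,
\[
\int_{1/c}^{2/c}W(t,cte)\,dt\le u(2/c,2e)-\tfrac12\le Ce^{-R^3}.
\]
Harnack's inequality gives $W(0,\cdot)\le Ce^{CR^2-R^3}\le e^{-R^2}$ on $B_{2R}$.

Proposition~\ref{prop:cone} also gives $c(|\nabla u|+\partial_eu)\le W$. So the part of $\nabla u$ orthogonal to $e$ is $O(W^{1/2})$. Interpolating with the bound on third derivatives, we see that $\Delta u-\partial_e^2u=O(e^{-R})$ on $B_R$ at time $0$. Hence $w(z):=u(0,ze)$ satisfies
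\[
w''+cw'+f(w)=O(e^{-R})\qquad\text{for }|z|\le R.
\]
Define $g$ by $g(\phi)=-\phi'$. Then $g'=c-f/g$, and by (F1), $f/g$ lies between two positive constants on $(0,1)$. The defect $\Theta:=w'+g(w)$ is bounded and satisfies
\[
\Theta'=-\frac{f(w)}{g(w)}\Theta+O(e^{-R}).
\]
Integrating from $-R$, we find $|\Theta|\le Ce^{-\eta R}$ for $|z|\le R/2$. Now $w'=-g(w)+\Theta$, $\phi'=-g(\phi)$, and $w(0)=\phi(0)$. Since $g$ is Lipschitz, Gr\"onwall's lemma completes the proof.
\end{proof}

\end{document}
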